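\documentclass[12pt,reqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\def\bN{\mathbb{N}}
\def\bF{\mathbb{F}}
\def\Tr{\mathrm{Tr}}
\def\var{\mathrm{var}\,}
\def\rank{\mathrm{rank}\,}
\def\ffi{\varphi}
\def\eps{\varepsilon}
\def\cH{\mathcal{H}}
\def\cR{\mathcal{R}}
\def\cS{\mathcal{S}}

\begin{document}
\baselineskip=16pt
\allowdisplaybreaks

\centerline{\LARGE Undecidability of trace inequalities}
\medskip
\centerline{\LARGE for the von Neumann entropy}
\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that, for some fixed number $n$ of parties, no algorithm decides whether a linear
inequality with integer coefficients holds for the von Neumann entropies of the marginals of all
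$n$-partite quantum states. No sound effective proof system yields all the valid inequalities,
and the quantum entropy cone is not semialgebraic. The proof combines simultaneous trace norm and
operator norm estimates for tensors with an encoding of Turing machines in which errors are
damped faster than they grow.
\end{abstract}

\section{Introduction}

The subject of this paper is the class of trace functions
\begin{equation}\label{F-1.1}
F(\rho)=\sum_{X\subset\{1,\dots,n\}}c_X\,\Tr\,\eta(\Phi_X(\rho)),\qquad\eta(x):=-x\log x,
\end{equation}
where $\rho$ is a density matrix on a tensor product of $n$ finite-dimensional spaces and
$\Phi_X$ is the partial trace onto the factors in $X$. We ask for which coefficients $F$ is
non-negative in all dimensions. The basic example is strong subadditivity, which Lieb and Ruskai
\cite{LR} deduced from Lieb's concavity theorem \cite{Li}. Entropy inequalities have since been a
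principal motive for the concavity theory of trace functions developed in \cite{Ep,CL,CFL,Hi}.
In that theory, the range of exponents left open by Hiai \cite{Hi} was settled by Zhang
\cite{Zh}, and Zhou \cite{Zo} has extended the result to general positive maps. One would like a
similarly complete answer for \eqref{F-1.1}. Pippenger \cite{Pi} posed this problem and solved it
for $n\le3$. For larger $n$, inequalities valid under exact constraints on the state were found
in \cite{LW,CLW}.

For the Shannon entropy, Zhang and Yeung \cite{ZY} found a new inequality by adjoining
conditionally independent copies of random variables, and Mat\'u\v s \cite{Ma} found infinitely
many. Constrained inequalities were shown to be undecidable by K\"uhne and Yashfe \cite{KY} and by
Li \cite{CL2}, and membership in the closed entropy cone by Yashfe \cite{Ya}. Sun \cite{Su2}
proved that linear rank cones are not semialgebraic. Such results do not pass directly to quantum
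states. Conditionally independent copies need not exist, and classical inequalities other than
monotonicity can fail as well \cite{Su1,Fa}. Moreover, the marginals of a quantum state cannot in
general be smoothed simultaneously: Collins \cite{Co} has disproved the conjecture to that effect
studied in \cite{DF}.

We show that the problem for \eqref{F-1.1} has no algorithmic answer, even for a fixed $n$ and
with no constraint on the state. Section 2 states the theorem and its consequences. In Section 3
we smooth many marginals at once when each party has several approximate copies. Section 4
derives from this a quantitative substitute for the construction of Zhang and Yeung. In Section 5
we use it to attach to any state an approximate rank function on words, and Section 6 completes
the proof. The appendix constructs the matrices needed for the counterexamples.

Three further ideas come from earlier work. The encoding of a matrix $s$ by the variable $y-xs$
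is that of Dowling geometries, as used in \cite{KY,Ya}. Damping errors by a factor $2$ at each
step of a computation is an idea of Mehta, Slofstra and Zhao \cite{MSZ}. Selecting an integer by a
supporting line of a convex curve is in the spirit of Hatami and Norin \cite{HN}.

\section{Trace functions of entropy type}

All Hilbert spaces are finite-dimensional, and the tensor factors are called {\it parties}. For a
state $\rho$ and a set $X$ of parties, $\rho_X$ is the marginal and $S(X):=\Tr\,\eta(\rho_X)$.
Unions are written by juxtaposition. We put $S(X|Y):=S(XY)-S(Y)$ and $I(X;Y):=S(X)-S(X|Y)$. Strong
subadditivity \cite{LR} is used in the two forms
\begin{equation}\label{F-2.1}
S(X|YZ)\le S(X|Y),\qquad S(X|Y)+S(X|Z)\ge0
\end{equation}
for disjoint $X,Y,Z$.

An {\it entropy form} is a function \eqref{F-1.1} with integer coefficients. It is {\it valid} if
it is non-negative on all states in all dimensions. A {\it code state} is the diagonal density
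matrix given by the distribution of $(L_1z,\dots,L_nz)$, where $z$ is uniform on a finite vector
space over $\bF_2$ and the $L_i$ are linear maps. Every marginal of a code state is a multiple of
a projection. We let $\bN=\{0,1,2,\dots\}$. The main result is the following.

\begin{thm}\label{T-2.1}
Let $\cH\subset\bN$ be recursively enumerable. There are positive integers $n,C$ and entropy
forms $F_0,F_1,F_2,D$ on $n$ parties such that the forms
$$
G_k:=(k^2-1)F_0-(2k-1)F_1+2F_2,\qquad k\in\bN,
$$
have the following properties.
\begin{itemize}
\item[\rm(1)] If $k\notin\cH$, then $G_k+C^{(k+1)^2}D\ge0$ for every quantum state.
\item[\rm(2)] If $k\in\cH$, then some code state has $D=0$ and $G_k=-\log2$.
\end{itemize}
\end{thm}

Before turning to the proof we draw the consequences. Write
$\|A\|_{1/2}:=(\Tr\,A^{1/2})^2$ for the Schatten anti-norm and $\|A\|_\infty$ for the operator
norm.

\begin{cor}\label{C-2.2}
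For every sufficiently large $n$ the following hold.
\begin{itemize}
\item[\rm(a)] The set of valid entropy forms on $n$ parties is not recursively enumerable. Hence
it is undecidable, and every sound, effectively axiomatized theory fails to prove some valid
$n$-party entropy inequality.
\item[\rm(b)] The closed convex cone generated by the vectors $(S(X))_X$ of $n$-partite states is
not semialgebraic.
\item[\rm(c)] It is undecidable whether given exponents $a_X,b_X\in\bN$ satisfy
$$
\prod_X\|\rho_X\|_{1/2}^{a_X}\,\|\rho_X\|_\infty^{b_X}\ge1
$$
for all $n$-partite states $\rho$.
\end{itemize}
\end{cor}

\begin{proof}
Take a non-recursive $\cH$, and ignore any parties beyond those of the theorem. The form
$G_k+C^{(k+1)^2}D$ is valid exactly when $k\notin\cH$, which gives (a).

If the cone were semialgebraic, then by the Tarski--Seidenberg theorem so would be the set of
real $k$ for which $G_k+\lambda D$ is non-negative on the cone for some real $\lambda$. Its
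intersection with $\bN$ would be finite or cofinite. That intersection is $\bN\setminus\cH$, so
(b) follows.

For (c), write the coefficients of $G_k+C^{(k+1)^2}D$ as $a_X-b_X$. We have
$-\log\|\rho_X\|_\infty\le S(X)\le\log\|\rho_X\|_{1/2}$, with equalities for code states. So the
resulting norm inequality also holds exactly when $k\notin\cH$.
\end{proof}

\section{Norm functions of tensors with approximate copies}

Let $V$ be a non-empty finite set of {\it variables}. A {\it system} over $V$ is a unit vector
$\psi$ together with a scale $t>0$. Its parties are a party $g$ and, for each $v\in V$, a list of
at most $30$ parties called the {\it copies} of $v$. In a system, $S$ denotes $t$ times the
entropy. The {\it holders} of $v$ are its copies and $g$. For $\delta>0$ we speak of a
{\it $\delta$-system} if
$$
S(x|y)\le\delta
$$
whenever $x$ is a copy and $y\ne x$ is a holder of the same variable. By \eqref{F-2.1} this
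property is kept when some copies are merged into $g$.

The {\it profile} of the system is the function $h$ which assigns to $I\subset V$ the value of $S$
on the set of first copies of the variables in $I$. For a set $X$ of copies, $\var X$ is the set
of variables having a copy in $X$.

In this section and the next, $C$ denotes absolute constants. We write $a\lesssim b$ for
$a\le b+C^{|V|}\delta$, and $a\approx b$ when both $a\lesssim b$ and $b\lesssim a$.

\begin{lemma}\label{L-3.1}
In a $\delta$-system, let $X$ be a set of copies. Then $S(x|X)\ge-\delta$ for every copy
$x\notin X$, and $S(X)\approx h(\var X)$.
\end{lemma}

\begin{proof}
By \eqref{F-2.1}, $S(x|X)\ge-S(x|g)\ge-\delta$. If $X$ contains a copy of the same variable as
$x$, then also $S(x|X)\le\delta$. Now enlarge $X$, one copy at a time, to the set of all copies of
the variables in $\var X$, and do the same for the set of their first copies.
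\end{proof}

A set $X$ of parties defines a {\it cut}, whose sides are $X$ and its complement. A vector $\xi$
is a matrix with respect to this cut, and we denote its trace norm and operator norm by
$\|\xi\|_{X,1}$ and $\|\xi\|_{X,\infty}$. These norms are dual to each other. The unit ball of
the first is the convex hull of the unit product vectors. An operator acting on one side
multiplies either norm by at most its own norm. For a unit vector and scale $1$,
\begin{equation}\label{F-3.1}
-2\log\|\xi\|_{X,\infty}\le S(X)\le2\log\|\xi\|_{X,1}.
\end{equation}
We regard $\psi^{\otimes N}$ as a vector with the same parties as $\psi$, and write $a\preceq b$
for $a\le\exp(NC^{|V|}\delta)\,b$.

\begin{thm}\label{T-3.2}
Let $\psi$ be a $\delta$-system of scale $1$ with at least four copies of each variable. Set
aside two copies $a_v,b_v$ of each $v$, and call the other copies free. There are vectors $\xi_N$
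with $\|\xi_N\|\le1$ and $\|\xi_N-\psi^{\otimes N}\|\to0$ such that, for every set $X$ of free
copies,
\begin{equation}\label{F-3.2}
\|\xi_N\|_{X,1}\preceq e^{Nh(\var X)/2},\qquad
\|\xi_N\|_{X,\infty}\preceq e^{-Nh(\var X)/2}.
\end{equation}
\end{thm}

The proof rests on an estimate for carrying one party across a cut.

\begin{lemma}\label{L-3.3}
Let $E$ act on two parties $x,y$, with $0\le E\le I$ and $\Tr_xE\le\kappa I$, where $\kappa\ge1$.
Let the cut $X'$ be obtained from $X$ by moving $x$ to the side of $y$. Then
$\|E\xi\|_{X',1}\le\kappa^{1/2}\|\xi\|_{X,1}$.
\end{lemma}

\begin{proof}
We may assume that $y\in X$, $x\notin X$ and $\xi=\alpha\otimes\beta$, with unit vectors $\alpha$
on $X$ and $\beta$ on its complement. Write $\beta=\sum_ie_i\otimes\beta_i$ for an orthonormal
basis $(e_i)$ of the party $x$. Then
$$
\|E\xi\|_{X',1}\le\sum_i\|E(\alpha\otimes e_i)\|\,\|\beta_i\|
\le\langle\alpha,(\Tr_xE^2)\alpha\rangle^{1/2}\le\kappa^{1/2}.\qedhere
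$$
\end{proof}

\noindent
{\it Proof of Theorem \ref{T-3.2}.}\enspace
Put $\Psi:=\psi^{\otimes N}$, and let $\rho_X$ denote the marginals of $\psi$. Call a contraction
$B$, depending on $N$, {\it gentle} if $\|B\Psi-\Psi\|\to0$. A product of a fixed number of gentle
contractions is gentle.

Let $P_X$ be the spectral projection of $\rho_X^{\otimes N}$ for the interval
$[e^{-N(S(X)+\delta)},e^{-N(S(X)-\delta)}]$. It is gentle by the law of large numbers, and
$\Tr\,P_X\le e^{N(S(X)+\delta)}$. For distinct holders $x,y$ of one variable define
$$
E_{xy}=E_{yx}:=(P_x\otimes P_y)P_{xy}(P_x\otimes P_y),\qquad\kappa:=e^{3N\delta}.
$$
This is a gentle positive contraction. If $x\ne g$, then
\begin{equation}\label{F-3.3}
\Tr_xE_{xy}\le P_y(\Tr_xP_{xy})P_y\le e^{N(S(xy)+\delta)}P_y\rho_y^{\otimes N}P_y\le\kappa I.
\end{equation}

Fix $v$ and write $a,b$ for $a_v,b_v$. For any other holder $y$ of $v$ put
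$T_y:=E_{ab}E_{by}E_{ab}$. Let $X$ be a cut which does not separate $a$ from $b$. We claim that
\begin{equation}\label{F-3.4}
\|T_y\xi\|_{X',1}\le\kappa\|\xi\|_{X,1}
\end{equation}
in each of the following cases:
\begin{itemize}
\item[(i)] $X'=X$;
\item[(ii)] $X'$ is obtained by moving $a$ and $b$ to the side of $y$;
\item[(iii)] $y\ne g$, and $X'$ is obtained by moving $y$ to the side of $a$ and $b$.
\end{itemize}
The rightmost factor of $T_y$ acts on one side of $X$. To the other two factors we apply Lemma
\ref{L-3.3} and \eqref{F-3.3}. In case (i) we move $b$ to $y$ and then back to $a$. In case (ii)
we move $b$ to $y$ and then $a$ to $b$. In case (iii) we move $y$ to $b$, after which the
remaining factor acts on one side. This proves \eqref{F-3.4}. Since $T_y$ is self-adjoint, (i)
and duality show that, at every set of free copies, $T_y$ increases {\it both} norms by a factor
of at most $\kappa$.

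Next let $X,X'$ be sets of free copies with $\var X=\var X'$. By (iii), $T_z$ allows us to remove
a copy $z$ from such a set. If $y$ is in the set and $z$ is a free copy of the same variable, then
$T_gT_zT_y$ allows us to add $z$: the pair $a,b$ moves to $y$, then $z$ moves to the pair, and the
pair returns to $g$. Hence some product $U$ of at most $90|V|$ operators $T$ satisfies
$\|U\xi\|_{X',1}\preceq\|\xi\|_{X,1}$ for all $\xi$. Let $U'$ be the corresponding product from
$X'$ to $X$. By duality, $\|U'^*\xi\|_{X',\infty}\preceq\|\xi\|_{X,\infty}$. Thus
$W_{X,X'}:=U'^*U$ is gentle and
\begin{equation}\label{F-3.5}
\|W_{X,X'}\xi\|_{X',p}\preceq\|\xi\|_{X,p},\qquad p=1,\infty.
\end{equation}

A single set $X$ is treated as follows. Given $\xi$ with $\|\xi\|\le1$, let $R$ be the spectral
projection of the $X$-marginal of $P_X\xi$ for the eigenvalues larger than
$e^{-N(S(X)-2\delta)}$. Then $\Tr\,R\le e^{N(S(X)-2\delta)}$, so that
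$\|RP_X\Psi\|^2\le e^{-N\delta}$. Therefore $B_X:=(I-R)P_X$ is gentle, and it acts only on $X$.
The $X$-marginal of $B_X\xi$ has rank at most $e^{N(S(X)+\delta)}$ and norm at most
$e^{-N(S(X)-2\delta)}$. By Lemma \ref{L-3.1}, $B_X\xi$ satisfies \eqref{F-3.2} at $X$.

Finally, choose two free copies $c_v,z_v$ of each $v$, and write $c_I:=\{c_v:v\in I\}$, and
similarly $z_I$. Start from $\Psi$. For each non-empty $I\subset V$ in turn, apply $B_{c_I}$,
formed from the current vector, and then $W_{c_I,z_I}$. This establishes \eqref{F-3.2} at $z_I$.
The operator $B_{c_I}$ does not harm the bounds already obtained at the sets $z_J$, because it
acts outside them. After that apply $W_{z_{\var X},X}$ for each set $X$ of free copies in turn.
Altogether at most $C^{|V|}$ operators $T$ are used, and each costs a factor of at most $\kappa$
in the earlier bounds. The resulting vector is $\xi_N$.\qed

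\section{Passage from norm estimates to conditional copies}

For $\emptyset\ne K\subset V$, let $V'$ consist of $V$ and a new variable $\bar v$ for each
$v\in V\setminus K$. Put $\bar v:=v$ for $v\in K$, and $\bar I:=\{\bar v:v\in I\}$. The next
theorem replaces the conditionally independent copy of \cite{ZY}. The dependence of the error on
$|V|$ will be important.

\begin{thm}\label{T-4.1}
Let a $\delta$-system over $V$ have profile $h$ and $15$ copies of each variable. There is a
$C^{|V|}\delta$-system over $V'$, with $15$ copies of each variable, whose profile $h'$ satisfies
\begin{equation}\label{F-4.1}
h'(I)\approx h(I)\approx h'(\bar I)\quad(I\subset V),\qquad h'(V')\gtrsim2h(V)-h(K).
\end{equation}
\end{thm}

We begin with a version in which the number of copies changes.

\begin{lemma}\label{L-4.2}
Let a $\delta$-system over $V$ have $m$ copies of each variable, where $7\le m\le20$. There is a
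$C^{|V|}\delta$-system over $V'$ satisfying \eqref{F-4.1}, with $2(m-5)$ copies of each variable
in $K$ and $m-5$ copies of each other variable.
\end{lemma}

\begin{proof}
By homogeneity we may assume that the scale is $1$. Name five copies of $v$ as
$a_v,b_v,c_v,x_v,y_v$, and call the remaining ones {\it outputs}. Take $\xi=\xi_N$ from Theorem
\ref{T-3.2}, and keep the notation of its proof. Define
$$
\xi':=\Bigl(\prod_{v\in K}E_{x_vy_v}\Bigr)\xi,\qquad
\omega:=\Tr_{c_K}|\xi\rangle\langle\xi|,\qquad
\ffi:=\Tr_{c_Ky_K}|\xi'\rangle\langle\xi'|.
$$
We regard a matrix on a space $H$ as a vector in $H\otimes\bar H$, so each party $x$ that has not
been traced out acquires a mirror party $\bar x$. The new system will be $\ffi/\|\ffi\|$ with
scale $1/N$.

The two complementary marginals of $\xi'$ have the same Hilbert--Schmidt norm. Put
$P:=P_{c_Ky_K}$ and fix $N$ so large that
$\langle\xi',P\xi'\rangle\ge1/2\ge e^{-N\delta}$. Then Lemma \ref{L-3.1} gives
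\begin{equation}\label{F-4.2}
\|\ffi\|\ge{\langle\xi',P\xi'\rangle\over(\Tr\,P)^{1/2}}\succeq\theta:=e^{-Nh(K)/2}.
\end{equation}
The vector $\omega$ is obtained from $\xi$ by applying to $c_K$ an operator of norm
$\|\xi\|_{c_K,\infty}\preceq\theta$. Hence
\begin{equation}\label{F-4.3}
\|\omega\|\preceq\theta,\qquad\|\omega\|_{Z,p}\preceq\theta\|\xi\|_{Z,p}\quad(p=1,\infty)
\end{equation}
for every set $Z$ of unbarred parties disjoint from $c_K$.

For $v\in K$ write $x,y,E$ for $x_v,y_v,E_{x_vy_v}$. With an orthonormal basis $(e_i)$ of $y$, put
$A_i:=(I\otimes\langle e_i|)E$ and $L_v:=\sum_iA_i\otimes\bar A_i$. Then $L_v$ maps the parties
$x,y,\bar x,\bar y$ to $x,\bar x$, and $\ffi=(\prod_{v\in K}L_v)\omega$. By \eqref{F-3.3},
$$
\sum_iA_i^*A_i=E^2\le I,\qquad\sum_iA_iA_i^*=\Tr_yE^2\le\kappa I.
$$
Writing $L_v$ as the row $(A_i\otimes I)_i$ times the column $(I\otimes\bar A_i)_i$, we get
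$\|L_v\|\le\kappa^{1/2}$. Consider a cut with $x,y$ on one side and $\bar x,\bar y$ on the other.
The Cauchy--Schwarz inequality on product vectors shows that $L_v$ and $L_v^*$ increase the trace
norm by factors of at most $1$ and $\kappa$, respectively. So $L_v$ increases both norms by a
factor of at most $\kappa$. Its Hilbert--Schmidt norm satisfies
\begin{equation}\label{F-4.4}
\|L_v\|_2^2=\sum_{i,j}|\Tr\,A_i^*A_j|^2=\Tr\,(\Tr_xE^2)^2\le\kappa\,\Tr\,E\preceq e^{Nh(v)}.
\end{equation}

Let $Z$ be a set of free copies disjoint from $c_Ky_K$. Let $Z^+$ be obtained by adding $y_v$
whenever $v\in K$ and $x_v\in Z$. The preceding bounds give
$\|\ffi\|_{Z,p}\preceq\theta\|\xi\|_{Z^+,p}$. From \eqref{F-4.3}, \eqref{F-4.4} and
$\|AB\|_1\le\|A\|_2\|B\|_2$ we also get $\|\ffi\|_{x_v\bar x_v,1}\preceq e^{Nh(v)/2}\theta$ for
$v\in K$. For the set $U$ of all unbarred parties, $\|\ffi\|_{U,1}=\|\xi'\|^2\le1$.

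Let $S'$ be the entropy of $\ffi/\|\ffi\|$ divided by $N$. It is invariant under exchanging all
parties with their mirrors, since the matrix $\ffi$ is Hermitian. By \eqref{F-3.1}, \eqref{F-3.2}
and \eqref{F-4.2},
\begin{equation}\label{F-4.5}
S'(Z)=S'(\bar Z)\approx h(\var Z),\qquad S'(x_v\bar x_v)\lesssim h(v)\ \ (v\in K),\qquad
S'(U)\lesssim h(K).
\end{equation}

We declare the outputs of $v$ to be copies of $v$ and their mirrors to be copies of $\bar v$. All
other parties are merged into a party $g'$. For distinct outputs $z,z'$ of $v$, \eqref{F-4.5}
gives $S'(z|z')\approx0$ and $S'(z|g')\le S'(z|x_v)\approx0$, and likewise for the mirrors. It
remains to compare an output $z$ of $v\in K$ with a mirror output $\bar w$ of $v$. Choose outputs
$z'\ne z$ and $w'\ne w$ of $v$. By \eqref{F-2.1} and \eqref{F-4.5},
\begin{align*}
S'(z\bar w)&\le S'(z\bar wx_v\bar x_v)+S'(x_v|z')+S'(\bar x_v|\bar w')\\
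&\lesssim S'(x_v\bar x_v)+S'(z|x_v)+S'(\bar w|\bar x_v)\lesssim h(v).
\end{align*}
As $S'(z)\approx S'(\bar w)\approx h(v)$, we have a $C^{|V|}\delta$-system. The first part of
\eqref{F-4.1} now follows from \eqref{F-4.5} and Lemma \ref{L-3.1}.

For the second part choose an output $z_v$ of each $v$. We have
$$
I(U;\bar x_K)\ge S'(\bar x_K)-\sum_{v\in K}S'(\bar x_v|x_v)\gtrsim h(K),
$$
and so, by \eqref{F-2.1},
$$
I(z_V;\bar z_V)\le I(U;\bar z_V)\le2S'(U)-I(U;\bar x_K)\lesssim h(K).
$$
Therefore $h'(V')\approx S'(z_V\bar z_V)\gtrsim2h(V)-h(K)$.
\end{proof}

\noindent
{\it Proof of Theorem \ref{T-4.1}.}\enspace
Lemma \ref{L-4.2} with $K=V$ raises the number of copies from $15$ to $20$. Apply the lemma again
with the given $K$, and merge the surplus copies into $g$.\qed

\section{Rank functions on words}

Let $\Gamma$ be a finite alphabet containing letters $0,1,\sigma_0,\sigma_1,\sigma_2$. Let $\cR$
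be a finite set of relations $w=w'$ between non-empty words of length at most $5$. From now on the
constants $C$ may depend on $\Gamma$ and $\cR$.

The set $V_0$ of variables consists of ten {\it vertices} $v_0,\dots,v_5,u_1,\dots,u_4$ and, for
each ordered pair $(x,y)$ of distinct vertices and each letter, an {\it edge} $e:x\to y$ labelled
by that letter. We call $y$ the {\it head} of $e$. Consider states $\rho$ on $n:=15|V_0|$ parties,
regarded as $15$ copies of each variable. A purification, with purifying party $g$, makes $\rho$ a
system of scale $1$. Let $h$ be its profile. Conditional entropies and mutual informations of
variables are computed with $h$.

We call the following pairs of words {\it matched}: the pairs $(w,w)$ with $2\le|w|\le5$, the
pairs $(s1,1s)$ with $s\in\Gamma$, and the two sides of any relation in $\cR$, each padded on the
right with $1$'s to length $5$. The {\it defects} are the following entropy forms:
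\begin{itemize}
\item[(D1)] $\sum_xh(x)-h(\text{all vertices})$, where the sum is over the vertices;
\item[(D2)] $h(e|xy)$, $h(y|xe)$ and $I(e;x)$ for every edge $e:x\to y$;
\item[(D3)] $h(y|e)$ if $e:x\to y$ has label $0$, and both $h(x|ye)$ and $I(e;y)$ if it has label
$1$;
\item[(D4)] $h(x|ye_0e_1e_2)$, where $e_i:x\to y$ has label $\sigma_i$;
\item[(D5)] $h(e|E\setminus\{e\})$, where $E$ is the set of edges of two simple directed paths
which have the same initial vertex and the same final vertex, share no other vertex, and spell a
matched pair, and where $e$ is the last edge of either path.
\end{itemize}

Let $\Delta$ be the sum of $S(x|y)$ over all copies $x$ and all holders $y\ne x$ of the same
variable. It is an entropy form in $\rho$, since complementary marginals of the purification have
equal entropy. For fixed $x$, any two of the fifteen terms have a non-negative sum by
\eqref{F-2.1}. Hence $\Delta$ is non-negative and is at least each of its terms. By Lemma
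\ref{L-3.1} every defect is at least $-\Delta$. If $d$ is the number of defects, the entropy form
\begin{equation}\label{F-5.1}
D:=(\text{sum of the defects})+(d+1)\Delta
\end{equation}
is therefore at least $\Delta$ and at least each defect. For a word $w$ of length $m\le5$ put
$F_w:=h(v_m|E)$, where $E$ is the set of edges spelling $w$ along $v_0,\dots,v_m$.

A {\it representation} assigns to the letters square matrices over $\bF_2$ which satisfy $\cR$, in
such a way that $0$ and $1$ are the zero and identity matrices and the map
$x\mapsto(x\sigma_0,x\sigma_1,x\sigma_2)$ is injective on row vectors.

\begin{thm}\label{T-5.1}
\begin{itemize}
\item[\rm(1)] For every representation there is a code state with $D=0$ and
$F_w=(\rank w)\log2$ for $|w|\le5$.
\item[\rm(2)] For every quantum state and every $\eps>D$ there is a real function $r$ on all
words, with $r(w)=F_w$ for $|w|\le5$, such that for all words $X,Y,Z$, possibly empty,
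\begin{align}
0\lesssim r(XYZ)&\lesssim r(Y),\qquad r(0)\lesssim0,\label{F-5.2}\\
r(XY)+r(YZ)&\lesssim r(Y)+r(XYZ),\label{F-5.3}\\
r(XwY)&\approx r(Xw'Y)\quad\text{if $w=w'$ is in $\cR$},\label{F-5.4}\\
r(X)&\lesssim r(X\sigma_0)+r(X\sigma_1)+r(X\sigma_2).\label{F-5.5}
\end{align}
Here and below, $\lesssim$ and $\approx$ allow an error $e^{CL^2}\eps$, where $L-1$ is the
greatest length of a word in the formula.
\end{itemize}
\end{thm}

\begin{proof}
(1)\enspace
Let the vertices be independent uniform row vectors, and let the edge $x\to y$ with label $s$ be
$y-xs$. Give all copies of a variable the same value. Then $\Delta$ and (D1)--(D4) vanish. Along a
simple path from $x$ to $y$ spelling $w$, the edges are jointly independent of $x$, and $y-xw$ is
the last edge plus a linear function of the earlier edges. This gives the value of $F_w$. It also
shows that (D5) vanishes, because matched words have the same matrix.

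(2)\enspace
We first enlarge the system. Give the ten vertices distinct colours. Let $V_\ell$ have $2^\ell$
vertices in the colour of each of $v_0,\dots,v_5$, the four vertices $u_i$, and all labelled edges
between vertices of different colours. The defects of $V_\ell$ are (D1) for all its vertices and
(D2)--(D5) for vertices of pairwise different colours. We claim that there are
$\eps_\ell$-systems over $V_0\subset V_1\subset\cdots$, beginning with the given one, where
\begin{equation}\label{F-5.6}
\eps_\ell=\exp(C4^\ell)\,\eps,
\end{equation}
such that the profile $h_\ell$ has all defects at most $\eps_\ell$ and differs from $h_j$ on
$V_j$ by at most $\eps_\ell$ for $j<\ell$.

To pass from $\ell$ to $\ell+1$ we double the six colours one after another. To double a colour in
the current set $V$, apply Theorem \ref{T-4.1} with $K$ consisting of the vertices of the other
colours and the edges between them. An instance of (D2)--(D5) involves at most one vertex of the
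doubled colour. So it lies in $V$ or in $\bar V$, and it is controlled by \eqref{F-4.1}. For (D1)
use (D2), by which the edges add almost no entropy to their endpoints. Up to the errors allowed,
the vertices of $V'$ then have joint entropy
$$
h'(V')\ge2h(V)-h(K)\ge2\sum_{x\in V}h(x)-\sum_{x\in K}h(x)=\sum_{x\in V'}h'(x),
$$
with the sums taken over vertices. Thus each doubling multiplies the error by at most $C^{|V|}$.
Since $|V_\ell|\le C4^\ell$, we obtain \eqref{F-5.6}.

Enumerate the vertices of the first six colours as $v_0,v_1,v_2,\dots$, so that the colours have
period $6$ and $V_\ell$ contains the first $6\cdot2^\ell$ of them. Let $r_j(w)$ be the conditional
entropy of $v_{j+|w|}$ given the edges spelling $w$ along $v_j,\dots,v_{j+|w|}$. Define $r(w)$ as
$r_0(w)$, computed in the first $h_\ell$ for which this makes sense.

For a formula with parameter $L$ we may compute everything in $h:=h_\ell$, where $\ell$ is least
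with $2^\ell\ge L+10$. This $h$ is submodular, and by Lemma \ref{L-3.1} it is monotone up to an
error $|V_\ell|\eps_\ell$. Each argument below uses these facts and the defects a number of times
polynomial in $L$. So the total error is at most $e^{CL^2}\eps$.

Let $e:x\to y$ be an edge and $W$ the set of vertices other than $y$. By (D1) and (D2),
\begin{equation}\label{F-5.7}
h(e)\approx h(e|x)\lesssim h(y)\approx h(y|W)\lesssim h(e|W).
\end{equation}
Edges not incident with $y$ are approximately functions of $W$. Hence
\begin{equation}\label{F-5.8}
I(e;A)\approx0\approx I(y;A)
\end{equation}
for every set $A$ of vertices other than $y$ and of edges not incident with $y$.

Take a labelled path along consecutive vertices. Let $E_{ik}$ be the set of its edges between
$v_i$ and $v_k$, and put $r[i,k]:=h(v_k|E_{ik})$. Let $i\le j\le k\le l$. By \eqref{F-5.8} we can
add the edges of $E_{kl}$ to the condition one at a time, so $r[j,k]\approx h(v_k|E_{jl})$. Also
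$h(v_l|v_kE_{kl})\approx0$ by (D2). It follows that
$$
r[j,k]-r[j,l]\approx h(v_k|v_lE_{jl})\ge h(v_k|v_lE_{il})\approx r[i,k]-r[i,l]\gtrsim0.
$$
Since $r[i,l]\le r[j,l]$, we have shown that
\begin{equation}\label{F-5.9}
r[i,l]\lesssim r[j,k],\qquad r[i,k]+r[j,l]\lesssim r[j,k]+r[i,l].
\end{equation}

Next let two simple paths, with edge sets $E,E'$ and common final vertex $z$, differ only in a
pair of segments as in (D5). Add the edges of $E'\setminus E$ to the condition in $h(z|E)$, in
their order along the path. Each but the last has a new head, so \eqref{F-5.8} applies. The last
is approximately a function of the other edges, by (D5). By symmetry,
$$
h(z|E)\approx h(z|EE')\approx h(z|E').
$$
Any six consecutive $v_i$ have different colours. For a matched pair $(w,w')$ we may therefore
reroute a segment spelling $w$ through the vertices $u_i$ so that it spells $w'$. We may then
return it to the original vertices, using the pair $(w',w')$. This gives
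\begin{equation}\label{F-5.10}
r_j(XwY)\approx r_j(Xw'Y).
\end{equation}

By (D2) and (D3), $r_i(1)\approx h(v_i)\approx h(v_{i+1})$. The case $j=k$ of \eqref{F-5.9} now
shows that a letter $1$ at either end of a path may be deleted. Together with \eqref{F-5.10} for
the pairs $(s1,1s)$, this yields
$$
r_j(w)\approx r_j(w1)\approx r_j(1w)\approx r_{j+1}(w).
$$
So the starting vertex is immaterial, and $1$'s may be inserted anywhere. Hence \eqref{F-5.2} and
\eqref{F-5.3} follow from \eqref{F-5.9} and (D3), and \eqref{F-5.4} follows from \eqref{F-5.10}.

Finally let $E$ spell $X$ from $v_0$ to $x:=v_{|X|}$. Put $y:=v_{|X|+1}$, and let $e_i:x\to y$
have label $\sigma_i$. By \eqref{F-5.8} and (D4),
$$
r(X)\approx h(x|Ey)\lesssim\sum_{i=0}^2h(e_i|Ey).
$$
By \eqref{F-5.7} and \eqref{F-5.8},
$h(e_i|Ey)=h(e_i|E)-h(y|E)+h(y|Ee_i)\lesssim r(X\sigma_i)$. This proves \eqref{F-5.5}.
\end{proof}

\section{Entropy inequalities attached to a Turing machine}

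Fix a recursively enumerable set $\cH$. We use a deterministic one-tape Turing machine with blank
symbol $\Box$ and initial state $q_0$. The input $k$ is written as $k$ symbols $\#$ immediately to
the left of the head, on an otherwise blank tape. We choose the machine so that:
\begin{itemize}
\item[(M1)] it halts on input $k$ if $k\in\cH$, and runs forever otherwise;
\item[(M2)] different inputs never lead to the same final configuration, even up to translation;
\item[(M3)] in $t$ steps on input $k$ it visits at most $C(k+1+\log(t+1))$ cells.
\end{itemize}
Any machine with (M1) can be modified to satisfy the other two conditions. For (M2), keep the
input on a separate track. For (M3), before each enlargement of the portion of tape in use, count
through all binary strings of that length on a spare track.

The alphabet $\Gamma$ consists of the machine states, the letters
$$
0,\ 1,\ \sigma_0,\ \sigma_1,\ \sigma_2,\ \tau_0,\ \tau_1,\ f_0,\ f_1,\ f_2,
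$$
and the {\it tape letters}. The tape letters are an end marker $\alpha$ and two letters $a^L,a^R$
for each tape symbol $a$. We abbreviate $s:=\#^L$. A configuration is written as
$\alpha XqY\alpha$. Here $X$ spells the tape to the left of the head in letters $a^L$, and $Y$
spells the rest, beginning with the scanned cell, in letters $a^R$. The instructions of the
machine become {\it rules} $\lambda\to\mu$ of the forms
$$
qa^R\to b^Lq'\quad\text{(right move)},\qquad c^Lqa^R\to q'c^Rb^R\quad\text{(left move)}.
$$

For words $\mu,\lambda_0,\lambda_1$, let $\mu\sqsupseteq\lambda_0\oplus\lambda_1$ stand for the
three relations
\begin{equation}\label{F-6.1}
\tau_0\mu\sigma_0=\lambda_0,\qquad\tau_1\mu\sigma_1=\lambda_1,\qquad\tau_0\mu\sigma_1=0.
\end{equation}
Let $\mu\equiv\lambda_0\oplus\lambda_1$ stand for these together with
\begin{equation}\label{F-6.2}
\mu\sigma_0=\sigma_0\lambda_0,\qquad\mu\sigma_1=\sigma_1\lambda_1,\qquad\mu\sigma_2=0.
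\end{equation}
The set $\cR$ consists of the following relations, in which all words have length at most $5$:
\begin{itemize}
\item[(R1)] $\alpha\Box^L=\alpha$ and $\Box^R\alpha=\alpha$, and each $\sigma_i$ and $\tau_i$
commutes with each tape letter;
\item[(R2)] $\mu\sqsupseteq\lambda\oplus\lambda$ for every rule $\lambda\to\mu$;
\item[(R3)] $f_0\equiv q_0\oplus sf_0$, \ $f_1\equiv sf_0\oplus sf_1$, \
$f_2\equiv sf_1\oplus sf_2$.
\end{itemize}
We apply Section 5 to $\Gamma$ and $\cR$. The form $D$ is given by \eqref{F-5.1}, and $F_i$ is the
form $F_w$ for the word $w=\alpha f_i\alpha$, $i=0,1,2$.

\begin{lemma}\label{L-6.1}
Let $r$ be as in Theorem \ref{T-5.1}\,(2), and let $X,Y$ be words in the tape letters. If
$\mu\sqsupseteq\lambda_0\oplus\lambda_1$ is in $\cR$, then
$$
r(X\mu Y)\gtrsim r(X\lambda_0Y)+r(X\lambda_1Y).
$$
If $\mu\equiv\lambda_0\oplus\lambda_1$ is in $\cR$, then the same holds with $\approx$.
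\end{lemma}

\begin{proof}
Put $w:=X\mu Y$. By \eqref{F-5.3} and \eqref{F-5.2},
$$
r(w)+r(\tau_0w\sigma_1)\gtrsim r(\tau_0w)+r(w\sigma_1)
\gtrsim r(\tau_0w\sigma_0)+r(\tau_1w\sigma_1).
$$
By \eqref{F-5.4} and (R1) we may move $\tau_i$ and $\sigma_j$ next to $\mu$. Then \eqref{F-6.1}
gives $r(\tau_iw\sigma_i)\approx r(X\lambda_iY)$ and
$r(\tau_0w\sigma_1)\approx r(X0Y)\lesssim0$. This proves the first assertion. In the same way
\eqref{F-6.2} gives $r(w\sigma_i)\approx r(\sigma_iX\lambda_iY)\lesssim r(X\lambda_iY)$ for
$i=0,1$, and $r(w\sigma_2)\lesssim0$. The reverse inequality then follows from \eqref{F-5.5}.
\end{proof}

\noindent
{\it Proof of Theorem \ref{T-2.1}.}\enspace
(1)\enspace
Take any state and any $\eps>D$, and let $r$ be given by Theorem \ref{T-5.1}\,(2). Put
$$
m_j:=r(\alpha s^jq_0\alpha),\qquad g_i(j):=r(\alpha s^jf_i\alpha),
$$
so that $g_i(0)=F_i$. Let $k\notin\cH$, and let $c_0=\alpha s^kq_0\alpha,\ c_1,c_2,\dots$ be the
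configurations of the infinite computation on input $k$, written without superfluous blanks.
After a bounded number of blanks are inserted next to the end markers, as (R1) allows, $c_t$ and
$c_{t+1}$ take the forms $X\lambda Y$ and $X\mu Y$ for a rule $\lambda\to\mu$. By Lemma
\ref{L-6.1}, \eqref{F-5.2} and (M3),
$$
2r(c_t)\le r(c_{t+1})+\gamma_t\eps,\qquad r(c_t)\le r(\emptyset)+\gamma_t\eps,
$$
where $\emptyset$ is the empty word and $\gamma_t:=\exp\{C(k+1+\log(t+1))^2\}$. Iterate the first
inequality. By the second, $\limsup_t2^{-t}r(c_t)\le0$. Hence
\begin{equation}\label{F-6.3}
m_k=r(c_0)\le\eps\sum_{t=0}^\infty2^{-t}\gamma_t\le e^{C(k+1)^2}\eps.
\end{equation}

In the rest of the proof $\approx$ and $\gtrsim$ allow an error $e^{C(k+1)^2}\eps$. For
$0\le j\le k$, Lemma \ref{L-6.1} and (R3) give
$$
g_0(j)\approx m_j+g_0(j+1),\qquad g_i(j)\approx g_{i-1}(j+1)+g_i(j+1)\quad(i=1,2).
$$
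Put $p(j):=(j-k)^2-1$ and
$$
Q_j:=p(j)g_0(j)+(2(j-k)+1)g_1(j)+2g_2(j).
$$
Then $Q_0=G_k$ and $Q_j\approx p(j)m_j+Q_{j+1}$. We have $p(j)\ge0$ for $j<k$ and $p(k)=-1$, while
$Q_{k+1}=3g_1(k+1)+2g_2(k+1)\gtrsim0$. Therefore $G_k\gtrsim-m_k$, and \eqref{F-6.3} gives
$G_k\ge-e^{C(k+1)^2}\eps$. The constant depends only on the machine. Letting $\eps\searrow D$ and
enlarging the constant to an integer, we obtain (1).

(2)\enspace
Let $k\in\cH$. By Lemma \ref{L-A.1} below and Theorem \ref{T-5.1}\,(1), some code state has $D=0$
and $F_i=\binom ki\log2$. For this state
$$
G_k=\{k^2-1-(2k-1)k+k(k-1)\}\log2=-\log2.
$$
This completes the proof.\qed

\begin{remark}\label{R-6.2}\rm
The inequalities in (1) hold for all states, while the counterexamples in (2) are code states. So
Corollary \ref{C-2.2} remains true for every class of states containing the code states, for
instance the separable states or the mixed stabilizer states.
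\end{remark}

\begin{remark}\label{R-6.3}\rm
The number $n=15(10+90|\Gamma|)$ of parties is large, and we have not tried to reduce it. The
theorem does not decide whether strong subadditivity describes the entropy cone for $n=4$. It also
concerns exact validity only, and does not exclude approximating the cone to a prescribed
accuracy.
\end{remark}

\appendix

\section{Matrices attached to a halting computation}

Here we construct the representation used in the proof of Theorem \ref{T-2.1}\,(2). The notation
is that of Section 6.

\begin{lemma}\label{L-A.1}
If $k\in\cH$, then there is a representation with $\rank(\alpha f_i\alpha)=\binom ki$ for
$i=0,1,2$.
\end{lemma}

\begin{proof}
A {\it stack} is a sequence $u=(u_1,u_2,\dots)$ of tape symbols which is eventually blank. We
write $au:=(a,u_1,u_2,\dots)$ and let $o$ be the blank stack. A configuration is a triple
$(u,q,v)$, where both stacks are read outwards from the head and $v_1$ is the scanned symbol.

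Suppose that on input $k$ the machine halts after $T$ steps in the configuration $c_*$. If a
configuration $c$ reaches $c_*$ in $j\le T$ steps, let $A(c)$ be the set of all binary strings of
length $T-j$. Otherwise let $A(c)$ be the empty set. Every configuration has finitely many
predecessors, so only finitely many $A(c)$ are non-empty. For a set $A$ of binary strings put
$A_i:=\{w:iw\in A\}$ and $iA:=\{iw:w\in A\}$. The machine is deterministic and $c_*$ has no
successor, so
\begin{equation}\label{F-A.1}
A(c')_0=A(c')_1=A(c)\quad\text{whenever $c'$ is the successor of $c$}.
\end{equation}

Let $\cS$ be the set of stacks which are blank beyond position $m$. We take $m$ so large that
$\cS$ contains both stacks of every $c$ with $A(c)$ non-empty. Note that $u\notin\cS$ implies
$au\notin\cS$. Let $A(u,f_i,v)$ be empty unless $u,v\in\cS$, and define it for $u,v\in\cS$ by
\begin{equation}\label{F-A.2}
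\begin{aligned}
A(u,f_0,v)&:=0A(u,q_0,v)\cup1A(\#u,f_0,v),\\
A(u,f_i,v)&:=0A(\#u,f_{i-1},v)\cup1A(\#u,f_i,v),\qquad i=1,2.
\end{aligned}
\end{equation}
The recursion terminates because $\#^{m+1}u\notin\cS$. Let $B$ be the set of binary strings up to
a length so large that $B$ contains all the sets $A(\cdot)$. For $A\subset B$ let $\Pi_A$ be the
diagonal $B\times B$ matrix over $\bF_2$ whose diagonal is the indicator of $A$.

Our matrices are indexed by $\cS\times B$. Let $J_a$ be the $\cS\times\cS$ matrix whose $(u,u')$
entry is $1$ if $u'=au$ and $0$ otherwise. Put $a^L:=J_a\otimes I$ and
$a^R:=J_a^{\mathsf T}\otimes I$, and let $\alpha$ be the coordinate projection onto
$\{o\}\times B$. For $i=0,1$ let $K_i$ be the $B\times B$ matrix whose $(w,w')$ entry is $1$ if
$w=iw'$ and $0$ otherwise. Let $K_2$ be the coordinate projection onto the empty string. Put
$\sigma_i:=I\otimes K_i$ and $\tau_i:=I\otimes K_i^{\mathsf T}$. Finally, if $q$ is a machine
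state or one of $f_0,f_1,f_2$, let its $(u,v)$ block be $\Pi_{A(u,q,v)}$. The letters $0$ and $1$
are the zero and identity matrices.

Every coordinate of a row vector $x$ occurs in one of $x\sigma_0,x\sigma_1,x\sigma_2$, which gives
the required injectivity. The relations (R1) hold because $\Box o=o$ and because the matrices
required to commute act on different tensor factors. For $i,j\in\{0,1\}$,
$$
K_i^{\mathsf T}\Pi_AK_j=\delta_{ij}\Pi_{A_i},\qquad\Pi_AK_i=K_i\Pi_{A_i},
$$
and $\Pi_AK_2=0$ if $A$ does not contain the empty string. Moreover, the $(u,v)$ blocks of $a^Lq$,
$qa^R$ and $qa^Rb^R$ are $\Pi_{A(au,q,v)}$, $\Pi_{A(u,q,av)}$ and $\Pi_{A(u,q,abv)}$, and
similarly for $c^Lqa^R$. Thus (R2) follows block by block from \eqref{F-A.1}, and (R3) from
\eqref{F-A.2}.

By (M2), $|A(\#^jo,q_0,o)|$ is $1$ for $j=k$ and $0$ for $j\ne k$. Downward induction in
\eqref{F-A.2} shows that $|A(\#^jo,f_i,o)|$ is $0$ for $j>k$ and $\binom{k-j}i$ for $j\le k$. As
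$\rank(\alpha f_i\alpha)=|A(o,f_i,o)|$, the lemma follows.
\end{proof}

\end{document}
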